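\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Existence results for Einstein metrics with timelike Cauchy data and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Einstein equations are solved locally for arbitrary smooth Cauchy data on a timelike hypersurface ruled by null geodesics, and the solution is shown never to be unique. As a consequence, every smooth Lorentz manifold of dimension at least three is locally a hypersurface in a smooth Ricci-flat Lorentz manifold. This removes analyticity from the Campbell--Magaard theorem. The same construction shows that pseudoconvexity is the sharp condition for unique continuation at every Einstein metric. It also gives non-stationary vacuum black hole exteriors which coincide with Schwarzschild, or Schwarzschild--anti-de Sitter, outside a compact set.
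\end{abstract}

\maketitle

\section{Introduction.}

This paper is concerned with the Cauchy problem for the Einstein equation
\begin{equation}\label{e1.1}
\Ric_g=\lambda g
\end{equation}
when the data are given on a timelike hypersurface. Let $\Sigma$ be a manifold of dimension $n\geq 3$. By \emph{timelike Cauchy data} on $\Sigma$ we mean a Lorentz metric $\gamma$ and a symmetric bilinear form $A$, with trace $H$, which satisfy the Gauss--Codazzi constraints
\begin{equation}\label{e1.2}
\dv_\gamma(A-H\gamma)=0,\qquad H^2-|A|^2=R_\gamma-(n-1)\lambda .
\end{equation}
A \emph{solution} is a Lorentz manifold $(M^{n+1},g)$ satisfying \eqref{e1.1} which contains $\Sigma$ as a two-sided hypersurface with fundamental forms $(\gamma,A)$. Two solutions are \emph{equivalent near} $p\in\Sigma$ if there is an isometry between them near $p$ which fixes $\Sigma$ pointwise and preserves its sides. Smooth always means $C^\infty$.

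For Riemannian metrics, Anderson and Herzlich \cite{AH} proved that $(\gamma,A)$ determine $g$ locally, and that the same is true of the Fefferman--Graham data at conformal infinity; see also Biquard \cite{Bi}. Existence holds for analytic data, and fails for general smooth data, cf.~\cite{AMM}. The timelike problem is ill-posed as well, and the theorems of Cauchy--Kovalevskaya and Holmgren suggest that it should behave in the same way.

\medskip

Our first purpose is to show that it behaves in the opposite way. Call the data \emph{null ruled} near $p$ if there is a function $u$ near $p$ in $\Sigma$ with
\begin{equation}\label{e1.3}
du\neq0,\qquad \gamma(\nabla u,\nabla u)=0,\qquad A(\nabla u,\nabla u)=0 .
\end{equation}
The integral curves of $\nabla u$ are then null geodesics of any solution.

\begin{theorem}\label{t1.1}
Let $(\gamma,A)$ be smooth timelike Cauchy data which are null ruled near $p\in\Sigma$. Then \eqref{e1.1} has a smooth solution with these data in a neighborhood of $p$.

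The solution is never unique. Given any smooth solution $g_0$, there is a smooth solution near $p$ which coincides with $g_0$ on a prescribed side of $\Sigma$ and is not equivalent to $g_0$ near $p$.
\end{theorem}

No analyticity, symmetry or smallness is assumed. Umbilic data are always null ruled. Thus every smooth scalar-flat Lorentz metric is locally a totally geodesic hypersurface in a smooth vacuum spacetime. In Riemannian signature this can happen only for analytic metrics. More generally, the equations \eqref{e1.2}--\eqref{e1.3} can be solved for $A$ whatever $\gamma$ may be, and this gives the following embedding theorem.

\begin{corollary}\label{c1.2}
Let $(\Sigma,\gamma)$ be a smooth Lorentz manifold of dimension $n\geq3$, and let $\lambda\in\mathbb R$. Then every point of $\Sigma$ has a neighborhood which embeds isometrically in a smooth Lorentz manifold of dimension $n+1$ with $\Ric=\lambda g$.
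\end{corollary}

For analytic $\gamma$ this is the classical theorem of Campbell \cite{Ca} and Magaard \cite{Ma}, extended to $\lambda\neq0$ in \cite{DR}. Those proofs rest on the Cauchy--Kovalevskaya theorem.

\medskip

Our second purpose is to locate the limits of unique continuation and of isometry extension. Let $\{f=0\}$ be timelike at $p$, with $df(p)\ne0$. It is \emph{strongly pseudoconvex} there if $\nabla^2f(k,k)<0$ for all null vectors $k\neq0$ tangent to it. Under this condition, Einstein metrics and their Killing fields continue uniquely from $\{f<0\}$ across $p$, by work of Alexakis \cite{Al} and Ionescu--Klainerman \cite{IK}. Apart from the borderline case, the condition is necessary, and this is so at every solution.

\begin{theorem}\label{t1.3}
Let $g_0$ be any smooth Lorentz Einstein metric in dimension $n+1\geq4$, and let $\{f=0\}$ be timelike at $p$. Suppose $\nabla^2f(k,k)>0$ for some null vector $k$ tangent to $\{f=0\}$ at $p$. Then there is a smooth Einstein metric $g$ near $p$ with $g=g_0$ on $\{f\leq0\}$, such that no isometry from $g$ to $g_0$ near $p$ is the identity on $\{f\leq0\}$.
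\end{theorem}

The next result is global. Near infinity, unique continuation does hold for data given on a long enough time interval. This is due to Holzegel--Shao \cite{HS} in the anti-de Sitter case; see Alexakis--Schlue \cite{AS} for the extension of time translations in the asymptotically flat case. One may then ask, in the spirit of \cite{An} and \cite{AH}, whether the behavior near infinity for all time determines the region outside the black hole, and whether the symmetries at infinity extend to it. Both answers are negative.

\begin{theorem}\label{t1.4}
Let $g_0$ be a Schwarzschild or Schwarzschild--anti-de Sitter metric of positive mass in dimension $n+1\geq4$, and let $\mathcal D$ be an exterior region of its Kruskal extension. Let $\mathcal W$ be any neighborhood of a point of the bifurcation sphere. Then there is a smooth Einstein metric $g$ on a neighborhood of $\overline{\mathcal D}$ with the following properties.

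{\rm (i)} $g=g_0$ outside $\mathcal W$.

{\rm (ii)} There is a point $q\in\mathcal D$, from which light rays of $g$ reach infinity in both time directions, such that $g$ has no timelike Killing field on any neighborhood of $q$.

{\rm (iii)} The static Killing field does not extend from infinity to a Killing field of $(\mathcal D,g)$.
\end{theorem}

Thus a dynamical vacuum black hole exterior can look exactly like Schwarzschild, for all time, outside any given radius larger than that of the horizon. In Riemannian signature, counterexamples to isometry extension were recently found by Delay \cite{De}, by a bifurcation argument. That mechanism is different, since by \cite{AH} it has to change the Cauchy data at infinity.

\medskip

For linear equations, Alinhac and Baouendi \cite{AB} showed that without pseudoconvexity, uniqueness can be destroyed by adding a suitable complex potential. Guisset and Shao \cite{GS} extended this to conformal infinity, and raised the question for fixed nonlinear wave equations and for the Einstein equations. M\'etivier \cite{Me} showed that Holmgren's theorem fails for certain analytic nonlinear systems. As in \cite{AB}, we place high frequency waves in thin layers accumulating at $\Sigma$. The main difficulty is that there is no free potential to take up the errors. They are cancelled instead by the cubic interaction of three almost parallel gravitational waves, which can produce an essentially arbitrary slowly varying source. A second difficulty is that the waves have positive energy. Its gravitational field is much larger than the error being cancelled, and has to be absorbed in advance by the preceding layer.

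Several of the ideas used are borrowed. High frequency gravitational waves go back to \cite{CB}, and the scaling is that of the Penrose limit \cite{Pe}. The use of oscillations to cancel errors originates with Nash \cite{Na}. Nonlinear interactions serve as controls in \cite{AgS} and as artificial sources in \cite{KLU}. Coordinates and linear theory are discussed in \S2, and the interaction is computed in \S3. Theorem 1.1 is proved in \S4, and the remaining results in \S5.

\section{Null Coordinates and Cauchy Data}

Set $E(g)=\Ric_g-\lambda g$ and $\beta_gS=\dv S-\frac12d\tr S$. The linearization of $E$ is
\begin{equation}\label{e2.1}
E'_g(h)=\tfrac12\Delta_Lh-\lambda h+\delta^*\beta_gh ,
\end{equation}
where $\Delta_L=-\Box+\cdots$ is the Lichnerowicz operator and $\delta^*$ is the symmetrized covariant derivative. We use the Bianchi identity $\beta_gE(g)=0$ in the following three ways. First, $\beta_gE(g+h)=(\beta_g-\beta_{g+h})E(g+h)$. Second, $\beta_gE'_g(h)$ is a bilinear differential expression in $h$ and $E(g)$. Third, every term of $\beta_gE''_g(h,k)$ contains $E(g)$, $E'_g(h)$ or $E'_g(k)$, possibly differentiated.

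Given timelike Cauchy data, the tangential components of \eqref{e1.1} for a metric $dt^2+\gamma_t$ determine the Taylor series of $\gamma_t$ at $t=0$. By \eqref{e1.2} and the Bianchi identity, the other components hold to infinite order. Borel's lemma thus gives a smooth metric $g_0$ inducing $(\gamma,A)$, with $E(g_0)$ vanishing to infinite order on $\Sigma$.

Now assume \eqref{e1.3}, and let $k=\nabla u$. Choose a hypersurface $Y$ through $p$ transverse to $k$, and extend $u$ from $Y\cap\Sigma$ to $Y$ so that its differential along $Y\cap\Sigma$ is $g_0(k,\cdot)|_{TY}$. Solve the eikonal equation of $g_0$ with these data and with $\nabla u=k$ at $p$. The characteristics issuing from $Y\cap\Sigma$ are the integral curves of $k$, and so lie in $\Sigma$. Take coordinates $(u,x^1,\dots,x^{n-1})$ on $Y$ with $x^1=0$ on $\Sigma$, extend them to be constant along $\nabla u$, and let $v$ be the parameter along $\nabla u$. Then
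\begin{equation}\label{e2.2}
g_0=2\,du\,dv+V\,du^2+2W_i\,du\,dx^i+c_{ij}\,dx^idx^j ,
\end{equation}
with $c_{ij}$ positive definite. We write $x=x^1$, so that $\Sigma=\{x=0\}$, and either side may be taken as $\{x>0\}$.

After a linear change of coordinates preserving these properties, $g_0$ equals $\eta=2\,du\,dv+\sum(dx^i)^2$ at $p=0$. Dilate about $p$, and cut off $g_0-\eta$ outside $[-2,2]^{n+1}$. We may then assume that $g_0$ is \emph{normalized}, in the following sense:
\begin{itemize}
\item $g_0$ has the form \eqref{e2.2} on $\mathbb R^{n+1}$, and equals $\eta$ outside $[-5,5]^{n+1}$;
\item $|\lambda|\leq1$ and $\|g_0-\eta\|_{C^4}\leq\delta$, where $\delta=\delta(n)$ is small;
\item $E(g_0)$ vanishes to infinite order on $\{x=0\}\cap[-1,1]^{n+1}$.
\end{itemize}

All estimates involve a large parameter $\mu$. We write $f=O(\e)$ if
\begin{equation}\label{e2.3}
|\partial^If|\leq C_I\,\mu^{|I|}\e\quad\text{for every multi-index }I,
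\end{equation}
with constants independent of $\mu$ and $\e$. We write $f=\cO(\e)$ if $f=O(\mu^\kappa\e)$. Here and below, $\kappa$ is an exponent which \emph{depends only on $n$}. A term is \emph{negligible} if it is $O(\mu^{-M})$ for all $M$, relative to the size of the data.

Finally, $\Ext$ denotes Seeley's linear extension operator \cite{Se} from an interval, or from a box by one coordinate at a time. It is scaled to the side lengths, and extensions are supported in the concentric box of twice the size. It is bounded on all $C^k$ and $H^k$, and its norm on $L^2$ is independent of the side lengths.

The next lemma solves the linearized equations in a box, without boundary conditions.

\begin{lemma}\label{l2.1}
Let $g$ equal $\eta$ outside $[-5,5]^{n+1}$, with $\|g-\eta\|_{C^4}\leq2\delta$ and $\partial^Ig=O(1)$ for $|I|\leq4$. Let $B\subset[-1,1]^{n+1}$ be a coordinate box with sides at least $\mu^{-1}$. Suppose that on $B$
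$$S=O(\e),\qquad\beta_gS=O(\e'),\qquad E(g)=O(\e'').$$
Then there is $h=\cO(\e)$ with $E'_g(h)=S+\cO(\e'+\e\e'')$ on $B$.
\end{lemma}

\begin{proof}
Write $B$ as the intersection of half-spaces $H_1,\dots,H_{2n+2}$. Let $e_k$ be the operator which keeps a function on $H_k$ and replaces it outside by its Seeley extension, so that $\Ext=e_{2n+2}\cdots e_1$. For a vector field $f$ supported in $[-5,5]^{n+1}$,
$$f-\Ext f=\sum f_k,\qquad f_k=(1-e_k)e_{k-1}\cdots e_1f,$$
and $f_k=0$ on $H_k$. Choose a narrow closed convex cone of $\eta$-spacelike directions pointing out of $H_k$, and a smooth probability density $\psi_k$ on the Euclidean unit sphere supported in this cone. Put $J_\omega f(y)=\int_0^\infty f(y-t\omega)\,dt$ and
$$Y=\sum_k\int\psi_k(\omega)\big[\omega\otimes J_\omega f_k+J_\omega f_k\otimes\omega-(J_\omega^2\,\partial_\alpha f_k^\alpha)\,\omega\otimes\omega\big]\,d\omega .$$
This is a conic solution operator of the type used in \cite{MT}. Direct differentiation gives $\partial_\alpha Y^{\alpha\beta}=(f-\Ext f)^\beta$, and $Y=0$ on $B$. Each integral is a convolution whose kernel is smooth off the origin and homogeneous of degree $-n$. Hence it maps $L^2_{\rm comp}$ to $H^1_{\rm loc}$. The support of $Y$ meets the causal past of a compact set in a compact set.

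Identify vectors and forms by $g$, and define $T$ by $T-\frac12(\tr T)g=Y$. Let $h$ be the retarded solution of $(\frac12\Delta_L-\lambda)h=\Ext S+T$. One has $\beta_g\Delta_Lh=\Delta_H\beta_gh+\nabla\Ric*h$, where $\Delta_H$ is the Hodge wave operator. So $\Gamma=\beta_gh$ is the retarded solution of
$$(\tfrac12\Delta_H-\lambda)\Gamma=\beta_g\Ext S+f-\Ext f+\partial g*Y+\nabla\Ric*h .$$
We choose $f$ to solve
\begin{equation}\label{e2.4}
f=-\beta_g\Ext S-\partial g*Y-\nabla\Ric*h .
\end{equation}
Let $\|f\|_k=\sum_{|I|\leq k}\mu^{-|I|}\|\partial^If\|_{L^2}$. Since $\partial g=O(1)$, the energy estimate bounds $\|h\|_k+\|\partial h\|_k$ on compact sets by $C_k$ times the $\|\cdot\|_k$ norm of the source on their past. Thus the part $\mathcal Kf$ of the right side of \eqref{e2.4} which is linear in $f$ satisfies
$$\|\mathcal Kf\|_0\leq C\delta\|f\|_0,\qquad\|\mathcal Kf\|_{k+1}\leq C_k\|f\|_k .$$
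For small $\delta$, \eqref{e2.4} has a solution in $L^2$. By induction on $k$ and Sobolev embedding, $f$ and $h$ are $\cO(\e)$.

On $B$ we have $Y=0$, and so $f=-\beta_gS-\nabla E(g)*h=\cO(\e'+\e\e'')$ there. The source for $\Gamma$ is $-\Ext f$, which depends only on $f|_B$. Hence $\Gamma=\cO(\e'+\e\e'')$, and the result follows from \eqref{e2.1}.
\end{proof}

\section{Waves on the Penrose Limit}

In the coordinates $U=\rho^2u$, $X^i=\rho x^i$, the metric \eqref{e2.2} becomes
\begin{equation}\label{e3.1}
\rho^2g_0=\hat g+2\rho^{-1}W_i\,dU\,dX^i+\rho^{-2}V\,dU^2,\qquad\hat g=2\,dU\,dv+c_{ij}\,dX^idX^j .
\end{equation}
In this section the arguments $(u,x^i)\in[-1,1]^n$ of $c_{ij}$ are regarded as parameters, independent of $(U,X)$. Then $\hat g$ is a plane wave metric with coefficients depending on $v$ only. Let $R_1,R_2,R_3$ be the first three derivatives of the operator $\Ric$ at $\hat g$, extended complex linearly, and let $\hat\beta=\beta_{\hat g}$. All operators constructed here act for fixed values of the parameters.

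Let $\Omega=\sqrt{\det c}$. For a symmetric tensor $S$, let $\tr_cS$ and $S^\circ$ be the trace and trace-free part of the block $S_{ij}$. The field $\partial_U$ is parallel, and the only curvature components are $R_{ivjv}$. Let $\{\mathbf e_i\}$ be the orthonormal frame of the span of the $\partial_{X^i}$ which is parallel along $\partial_v$ and is given by the matrix $c^{-1/2}$ at $v=0$. Then $\nabla\mathbf e_i$ takes values in $\mathbb R\partial_U$.

For a unit vector $\omega\in\mathbb R^{n-1}$, put $z=\int_0^vc^{ij}\omega_i\omega_j\,dv$. A \emph{phase} is a function
$$\Phi=aU+b\,\omega\cdot X+\varsigma z,\qquad a\neq0,$$
with $a,b,\varsigma$ real constants. Its \emph{detuning} is $\varpi=\varsigma+b^2/2a$, and $d\Phi$ is null exactly when $\varpi=0$.

\begin{lemma}\label{l3.1}
Fix an interval $|v|\leq\ell\leq1$. For each phase there are linear operators $\hat G$, $\hat H$, acting on tensors of the form $e^{\ii\Phi}\times$(amplitude depending on $v$), such that $(\hat GS)(\partial_U,\cdot)=0$ and
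\begin{equation}\label{e3.2}
S-R_1\hat GS=\hat H\hat\beta(S-R_1\hat GS).
\end{equation}
As a function of $(u,v,x^i)$, the output amplitude is bounded in $C^k$ by the $C^k$ norms of the input amplitude and its first $\kappa$ derivatives in $v$, times $C_k(1+|a|+|a|^{-1}+|b|+|\varsigma|)^\kappa$. The same holds with $x\partial_x$ in place of $\partial_x$ in these norms.
\end{lemma}

\begin{proof}
Suppose $h(\partial_U,\cdot)=0$, and let $\Gamma=\hat\beta h$. Then
\begin{equation}\label{e3.3}
\Gamma_U=-\tfrac12\partial_U\tr_ch,\qquad\Gamma_i=\partial_Uh_{vi}+\cdots,\qquad\Gamma_v=\partial_Uh_{vv}+\cdots .
\end{equation}
The omitted terms involve only $h_{jk}$ in the second formula, and only $h_{jk},h_{vj}$ in the third. Since $\partial_U=\ii a$, the pair $(h^\circ,\Gamma)$ may be prescribed freely, and it determines $h$ through a differential operator. Let $\hat H\Gamma$ be the tensor corresponding to $(0,\Gamma)$.

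By \eqref{e2.1} and the properties of $\partial_U$ and $\mathbf e_i$ above,
\begin{equation}\label{e3.4}
2R_1h(\partial_U,\cdot)=\partial_U\Gamma+d\Gamma_U,\qquad
2R_1h(\mathbf e_i,\mathbf e_j)=-\Box\big(h(\mathbf e_i,\mathbf e_j)\big)+2\delta^*\Gamma(\mathbf e_i,\mathbf e_j).
\end{equation}
Given $S$, set $\Gamma_U=\partial_U^{-1}S_{UU}$ and $\Gamma=\partial_U^{-1}(2S(\partial_U,\cdot)-d\Gamma_U)$. The equation $(R_1h)^\circ=S^\circ$ is then a set of scalar wave equations for $h^\circ$. For $f=f(v)$ one has
$$\Box(e^{\ii\Phi}\Omega^{-1/2}f)=2\ii a\,z_v\,e^{\ii\Phi}\Omega^{-1/2}(\partial_z+\ii\varpi)f ,$$
and we solve $(\partial_z+\ii\varpi)f=\varphi$ by
\begin{equation}\label{e3.5}
f(z)=\int_0^\infty e^{-\ii\varpi t}(\Ext\varphi)(z-t)\,dt .
\end{equation}
This defines $h=\hat GS$. The remainder $k=S-R_1h$ has $k(\partial_U,\cdot)=0$ and $k^\circ=0$, which gives \eqref{e3.2}. In the coordinates $(u,z,x^i)$ the integral \eqref{e3.5} commutes with all derivatives, and so its bounds are independent of $\varpi$. The estimates follow.
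\end{proof}

If $\varpi=0$ and $e$ is a constant trace-free matrix, the \emph{free wave} with phase $\Phi$ and polarization $e$ is the tensor $w$ determined by
$$w(\partial_U,\cdot)=0,\qquad\hat\beta w=0,\qquad w(\mathbf e_i,\mathbf e_j)=\Omega^{-1/2}e^{\ii\Phi}e_{ij}.$$
By \eqref{e3.4}, $R_1w=\hat H\hat\beta R_1w$. This vanishes when $\hat g$ is Ricci-flat.

Fix finitely many orthonormal pairs $(\omega_\alpha,\omega'_\alpha)$ such that the $\omega_\alpha$ span $\mathbb R^{n-1}$, and the matrices $e_\alpha=\omega_\alpha\otimes\omega_\alpha-\omega'_\alpha\otimes\omega'_\alpha$ form a basis of the trace-free symmetric matrices. Here we use $n\geq3$. Consider indices $\nu=(\alpha,\sigma)$ with $\sigma\in\{\frac12,\frac32,\dots\}$, and define $b>0$ by $\sigma=\frac12b^2(1+2^{-1/2})$. Let $\Phi_{\nu,1},\Phi_{\nu,2},\Phi_{\nu,3}$ be the null phases with $\omega=\omega_\alpha$ and
\begin{equation}\label{e3.6}
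(a_1,b_1)=(1,b),\qquad(a_2,b_2)=(\sqrt2,-b),\qquad(a_3,b_3)=(-1-\sqrt2,0).
\end{equation}
Their sum is $-\sigma z$, and the sum of any two has detuning $-\sigma$. Let $w_l=w_{\nu,l}$ be the corresponding free waves with polarization $e_\alpha$. Using $\hat G$ on $|v|\leq1$, define
\begin{equation}\label{e3.7}
D_\nu=2R_2(w_1,\overline{w}_1),\qquad
\Theta_\nu=R_3(w_1,w_2,w_3)-\sum_{\rm cyclic}R_2\big(w_1,\hat GR_2(w_2,w_3)\big).
\end{equation}
Both are independent of $(U,X)$. The tensor $\Theta_\nu$ is the coefficient of $t_1t_2t_3$ in the Ricci curvature of
\begin{equation}\label{e3.8}
\hat g+\sum t_lw_l-\sum_{k<l}t_kt_l\,\hat GR_2(w_k,w_l).
\end{equation}

For tensors $S$ depending only on $v$, one computes
\begin{equation}\label{e3.9}
\begin{gathered}
(\hat\beta S)_U=\Omega^{-1}(\Omega S_{UU})',\qquad(\hat\beta S)_i=\Omega^{-1}(\Omega S_{Ui})',\\
(\hat\beta S)_v=-\tfrac12(\tr_cS)'+\Omega^{-1}\Omega'S_{Uv}-\tfrac12c'_{ij}S^{ij}.
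\end{gathered}
\end{equation}
We call $(S_{UU},S_{Ui},\tr_cS)$ the \emph{flux} of $S$. Give $dU,dX^i,dv$ the weights $2,1,0$. The part of $S$ of weight at least $2$ then consists of the flux, $S_{Uv}$ and $S^\circ$.

\begin{lemma}\label{l3.2}
The tensors $\sigma^{-2}e^{\ii\sigma z}\Theta_\nu$ are bounded in $C^\infty$. In weights at least $2$,
\begin{equation}\label{e3.10}
\Theta_\nu=\sigma e^{-\ii\sigma z}(Z_\alpha+\sigma^{-1}Z'_\nu),
\end{equation}
where the $Z'_\nu$ are bounded in $C^\infty$. The tensors $Z_\alpha$ are smooth, real and have zero flux, and the $Z_\alpha^\circ$ form a basis of the trace-free tensors at each point.
\end{lemma}

\begin{proof}
Put $v'=\sigma v$ and $X'=\sqrt\sigma X$, and multiply \eqref{e3.8} by $\sigma$. Then $\sigma\hat g=2\,dU\,dv'+c_{ij}dX'^idX'^j$, and the differentials of the phases have components independent of $\sigma$. Each $v'$-derivative of a coefficient or amplitude carries a factor $\sigma^{-1}$. Two integrations by parts in \eqref{e3.5} give $f=\varphi/\ii\varpi$, up to an error of order $\varpi^{-2}$ in $C^\infty$. So, up to $\sigma^{-1}$ times a bounded term, the components of $e^{\ii\sigma z}\Theta_\nu$ in the new coordinates are given at each point by the same calculation with frozen coefficients and constant amplitudes. Returning to the old coordinates multiplies a component of weight $k$ by $\sigma^{2-k/2}$.

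The frozen metric is flat. Hence, by \eqref{e3.2} and the Bianchi identity, the terms of the Ricci curvature of \eqref{e3.8} in $t_l$ and in $t_kt_l$, $k\neq l$, vanish. The term in $t_1t_2t_3$ is therefore annihilated by $\hat\beta$. It oscillates in $v$, and so by \eqref{e3.9} its flux is zero. Its amplitude is real, because the polarizations are real and each term of $\Ric$ contains exactly two derivatives. This proves \eqref{e3.10}.

Since $\delta$ is small, it remains to show that $Z_\alpha^\circ$ is a non-zero multiple of $e_\alpha$ when $c_{ij}=\delta_{ij}$. Rotate so that $e_\alpha={\rm diag}(1,-1,0,\dots)$ and $\omega_\alpha\cdot X=X^1$, and compute modulo $t_1^2,t_2^2,t_3^2$. The frozen metric \eqref{e3.8} is invariant under translations and reflections of $X^j$ for $j\geq2$. So its $(ij)$ block is diagonal, with entries $c_1,\dots,c_{n-1}$ say. It also has $\nabla v=\partial_U$, and its volume density is $\Omega=\sqrt{c_1\cdots c_{n-1}}$. The Raychaudhuri equation and the formula for warped products give
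\begin{equation}\label{e3.11}
\Ric_{UU}=-\partial_U^2\log\Omega-\tfrac14\sum_j(\partial_U\log c_j)^2,\qquad
\Ric^j{}_j=-\tfrac12\Box\log c_j\quad(j\geq2,\ \text{no sum}).
\end{equation}
To first order $c_1=1+\psi$ and $c_2=1-\psi$, where $\psi=\sum t_le^{\ii\Phi_l}$, and the other $c_j$ equal $1$. Thus $\Omega=1-\frac12\partial_U^{-2}(\psi_U^2)$ to second order. Multiply the second formula in \eqref{e3.11} by $\Omega$, and take the mean $\langle\cdot\rangle$ over $(U,X)$. At third order this gives
$$\Ric_{jj}=-\tfrac12\partial_v\big\langle(\Omega-1)\,\partial_U\log c_j\big\rangle .$$
This vanishes for $j\geq3$, while
\begin{equation}\label{e3.12}
\Ric_{22}=-\tfrac14\partial_v\big\langle\psi_U\,\partial_U^{-2}(\psi_U^2)\big\rangle
=-\tfrac12\sigma\,a_1a_2a_3\,(a_1^{-2}+a_2^{-2}+a_3^{-2})\,t_1t_2t_3\,e^{-\ii\sigma v}\neq0 .
\end{equation}
The off-diagonal entries vanish by symmetry, and $\Ric_{11}=-\Ric_{22}$ since the flux is zero.
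\end{proof}

When $c_{ij}=\delta_{ij}$, the metric $\hat g+t\re w_{\nu,1}$ is itself a plane wave. The Raychaudhuri equation then shows that $D_\nu$ is a non-zero multiple of $d\Phi_{\nu,1}\otimes d\Phi_{\nu,1}$. Its flux is a multiple of $(1,b\omega_\alpha,b^2)$, and these vectors span $\mathbb R^{n+1}$. Fix a set $\mathcal N_0$ of $n+1$ indices for which they form a basis. For small $\delta$, the fluxes of $D_\nu$, $\nu\in\mathcal N_0$, still form a basis.

The following lemma is the heart of the construction. It says that the interactions \eqref{e3.7} generate all sources allowed by the Bianchi identity.

\begin{lemma}\label{l3.3}
There is $\ell>0$, and a linear map assigning to each real tensor $S(v)$, $|v|\leq\ell$, a real tensor $h(v)$, real numbers $m_\nu$ and complex numbers $\zeta_\nu$, such that
$$\hat TS=R_1h+\sum_{\nu\in\mathcal N_0}m_\nu D_\nu+\sum_\nu2\re(\zeta_\nu\Theta_\nu)$$
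satisfies
\begin{equation}\label{e3.13}
S-\hat TS=\hat H_0\hat\beta(S-\hat TS).
\end{equation}
Here $\hat H_0$ is a linear operator bounded on every $C^k$. With norms taken in $(u,v,x^i)$, one has for $0\leq l\leq k$
\begin{equation}\label{e3.14}
\|h\|_{C^k}+\|m_\nu\|_{C^k}+\sigma^l\|\zeta_\nu\|_{C^{k-l}}\leq C_k\|S\|_{C^{k+\kappa}} .
\end{equation}
\end{lemma}

\begin{proof}
We will arrange that $S'=S-\hat TS$ has zero flux at $v=0$, and that $S'_{Uv}$, $S'^\circ$, $S'_{vi}$, $S'_{vv}$ vanish identically. Then \eqref{e3.9} is a linear system of ordinary differential equations for the flux of $S'$, and its solution operator is $\hat H_0$.

Take as unknowns the $m_\nu$ and real functions $y=(y_0,(y_\alpha))$ in $L^2(-\ell,\ell)$. Define $h_0$ and $\zeta_\nu$ by
$$h_0''=2\Ext y_0,\quad h_0(0)=h_0'(0)=0,\qquad\sigma\zeta_\nu=\frac1{2\pi}\int(\Ext y_\alpha)\,e^{\ii\sigma z}\,dz .$$
Then $\Ext y_\alpha=\sum_\sigma2\re(\sigma\zeta_\nu e^{-\ii\sigma z})$ for $|z|<\pi$. The only second order term of $R_1(h_0\,dU^2)$ is $h_0''\,dU\,dv$. So by \eqref{e3.10}, in weights at least $2$,
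$$R_1(h_0\,dU^2)+\sum2\re(\zeta_\nu\Theta_\nu)=2y_0\,dU\,dv+\sum y_\alpha Z_\alpha+\mathcal Ky,$$
where $\mathcal K$ maps $H^k$ to $H^{k+1}$ for all $k\geq0$. (For the terms $Z_\nu'$, extend them periodically in $z$, expand them in Fourier series and apply Parseval's identity.) Moreover $\sup|\mathcal Ky|\leq C\|\mathcal Ky\|_{H^1(-1,1)}\leq C\|y\|_{L^2}$, with $C$ independent of $\ell$.

Add $\sum m_\nu D_\nu$, and consider the map sending $(y,m)$ to the $Uv$ component, the trace-free part, and the flux at $v=0$ of the result. On both sides use $\ell^{-1/4}\|\cdot\|_{L^2}$ for the functions and the Euclidean norm for the constants. Up to an operator of norm at most $C\ell^{1/4}$, the map is the direct sum of a pointwise invertible matrix acting on $y$ and an invertible matrix acting on $m$. It is therefore invertible for small $\ell$, which we now fix.

Since $\mathcal K$ gains a derivative, the inverse is bounded on every $H^k$. A derivative of order $l$ of the map with respect to the parameters sends $H^{k+l}$ to $H^k$, as each derivative produces at most a factor $\sigma$. Differentiating the equation gives \eqref{e3.14} for $h_0$, $m_\nu$ and $\zeta_\nu$ by induction.

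It remains to treat the weights $1$ and $0$. The map $(U,X)\mapsto(t^2U,tX)$ multiplies $\hat g$ by $t^2$, so that $R_1$ lowers the weight of a tensor $h(v)$ by $2$. Hence
$$R_1(2h_i\,dU\,dX^i)=(h_i''+\cdots)\,dv\,dX^i,\qquad R_1(f\,c_{ij}dX^idX^j)=(-\tfrac{n-1}2f''+\cdots)\,dv^2 ,$$
where the dots are linear terms of lower order. Solving these ordinary differential equations, with zero data at $v=0$, removes $S'_{vi}$ and $S'_{vv}$ and changes no other component.
\end{proof}

\section{Proof of Theorem 1.1}

By \S2, Theorem 1.1 follows from the next result. For existence it is applied on both sides of $\Sigma$, and for non-uniqueness on one side, with $g_0$ the given solution.

\begin{theorem}\label{t4.1}
Let $g_0$ be normalized. Then there are $\ell,d>0$ and a smooth solution $g$ of \eqref{e1.1} on
$$B=\{0\leq x\leq d,\ |v|\leq\ell\}\cap[-1,1]^{n+1},$$
such that $g-g_0$ vanishes to infinite order at $x=0$. Near no interior point of the face $\{x=0\}$ is there an isometry from $(B,g)$ into $(\{x\geq0\},g_0)$ fixing that face pointwise.

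The numbers $\ell$ and $d$ depend only on bounds for the derivatives of $g_0$.
\end{theorem}

The proof is an iteration, each step of which adds one layer of waves. We first work with a single layer $\{1\leq\mu x\leq4\}$. Set
\begin{equation}\label{e4.1}
\rho_1=\mu^{K_1},\qquad\rho=\mu^{K_2},\qquad K=8K_2,\qquad\tau=\mu^{-N}.
\end{equation}
The integers $K_1$ and $K_2\geq K_1+2$ are fixed below, in this order, and depend only on $n$. The integer $N$ is large. The constants in \eqref{e2.3} may depend on $N$, but the exponents $\kappa$ may not, and $\mu$ is always large in terms of $N$. The next layer has parameters
$$\mu_+=\mu^K,\qquad N_+\in\{N,N+1\},\qquad\tau_+=\mu_+^{-N_+}\in[\tau^{2K},\tau^K].$$
Note that $E(g_0)$ is negligible for $x\leq4\mu^{-1/K}$. The same is true of $\Ric_{\hat g}=E(g_0)_{vv}\,dv^2$.

Fix a smooth function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $\chi_0=\chi(\mu^{1/K}x)$, and $\chi_k=\chi(\mu x-k+1)$ for $k=1,2,3$. Thus $\chi_k$ passes from $1$ to $0$ on $k\leq\mu x\leq k+1$.

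We use the indices $\nu$ with $\sigma\leq\mu^2$, and keep the corresponding triples of waves apart as follows. Choose disjoint closed arcs $I_\nu\subset\mathbb R/2\pi\mathbb Z$ of equal length, comparable to $\mu^{-2}$. Let $\phi_\nu\geq0$ be rescaled copies of a fixed bump function, supported in $I_\nu$ and equal to $1$ on its middle third.

A \emph{profile} is a smooth function, or tensor, of $(u,v,x^i)$ and three angles $(s,\theta_1,\theta_2)$. We require that it be independent of $\theta$ for $s\notin\bigcup I_\nu$, and independent of $(s,\theta)$ outside the layer. It defines a function on spacetime by the substitution
\begin{equation}\label{e4.2}
s=\rho_1^2u,\qquad\theta_l=\Phi_{\nu,l}\ \text{ for }s\in I_\nu,\qquad U=\rho^2u,\quad X^i=\rho x^i .
\end{equation}
By the chain rule, the coordinate derivatives lift to commuting derivations on profiles. So $E$ and $\beta$ are defined on profiles, and the Bianchi identity holds for them. Let $\bar f$ be the mean of $f$ over $(s,\theta)$, and call $f$ \emph{slow} if $f=\bar f$. A profile is the sum of its mean, a part independent of $\theta$ with mean zero, and its non-zero Fourier modes in $\theta$. Differential operators with slow coefficients preserve these three parts.

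In the notation $O(\e)$ for profiles, each $\partial_s$ is allowed a factor $\mu^2$ and each $\partial_\theta$ a factor $1$. A bound is \emph{regular} if it holds with $\mu^{|I|}$ in \eqref{e2.3} replaced by $x^{-k}$, where $k$ is the number of $x$-derivatives.

Let $E_k$ be the $k^{\rm th}$ derivative at $h=0$ of $h\mapsto E(g_0+\rho^{-2}h)$, and let $\beta=\rho^{-2}\beta_{g_0}$. Call a term \emph{minor}, for data of size $O(\e)$, if it is $O(\mu^\kappa\rho_1\rho^{-1}\e)$ with $\kappa$ independent of $K_1$ and $K_2$. Here all components are taken in the basis $dU,dv,dX^i$. By \eqref{e3.1} and \eqref{e4.2},
\begin{equation}\label{e4.3}
E_k=R_k+\text{minor},\qquad\beta=\hat\beta+\text{minor},
\end{equation}
where on the right $(u,x^i,s)$ are parameters. Indeed, each omitted term contains either a coefficient with a factor $\rho^{-1}$, or one of the derivatives $\rho^{-2}\partial_u$, $\rho^{-2}\rho_1^2\partial_s$, $\rho^{-1}\partial_{x^i}$ in these parameters. Only finitely many exponents $\kappa$ occur in the minor terms below. We fix $K_2$ so large that all these terms are $O(\mu^{-1}\e)$.

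\begin{lemma}\label{l4.2}
Let $S=O(\e)$ be a profile with $\beta S=O(\e')$. Suppose that either

{\rm (a)} $\bar S=0$, or

{\rm (b)} these bounds are regular on $\{0\leq x\leq x_0\}$, where $x_0\leq4\mu^{-1/K}$, and $S=0$ for $\mu x\leq1$.

\noindent Then there is a profile $GS=\cO(\e)$, linear in $S$, with
\begin{equation}\label{e4.4}
E_1GS=S+\cO(\e'+\tau^{10}\e).
\end{equation}
In case {\rm (a)}, $G$ does not increase supports in $x$. In case {\rm (b)}, the bounds are regular and $GS=0$ for $\mu x\leq1$. The operator $G$ preserves the three parts of a profile and each Fourier mode in $\theta$. On the non-zero modes, $GS=\hat GS+\text{minor}+\cO(\e')$.
\end{lemma}

\begin{proof}
Treat the three parts separately. A mode $l\in\mathbb Z^2\setminus\{0\}$ has the phase $l_1\Phi_{\nu,1}+l_2\Phi_{\nu,2}$, for which $|a|=|l_1+\sqrt2\,l_2|\geq(C|l|)^{-1}$. So Lemma \ref{l3.1} applies mode by mode, with total loss $\mu^\kappa$. Put $S_0=S$ and $S_{k+1}=S_k-E_1\hat GS_k$. By \eqref{e3.2} and \eqref{e4.3},
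$$S_{k+1}=\hat H\beta S_{k+1}+(\text{minor relative to }S_k).$$
The Bianchi identity shows that $\beta S_{k+1}-\beta S$ is negligible. Hence $S_k=O(\mu^{-k}\e)+\cO(\e')$, and we set $GS=\sum_{k<10N}\hat GS_k$.

For the part independent of $\theta$ with mean zero, use \eqref{e3.1} with $\rho_1$ in place of $\rho$. Then $s=U$, and the Fourier modes in $s$ have phases with $b=\varsigma=0$. The errors in \eqref{e4.3} now have relative size $\mu^\kappa\rho_1^{-1}$, with $\kappa$ independent of $K_1$. We fix $K_1$ so that this is at most $\mu^{-1}$, and the same iteration applies.

For the mean, in case (b), we integrate in $x$. Let $\partial_x^{-1}=\int_0^x$. This operator improves a regular bound by the factor $x_0$. Work in the coordinates \eqref{e2.2}, and let $h$ have only components tangent to the level sets of $x$, equal to those of $-2\partial_x^{-2}(S/g_0^{11})$. Then $S_1=S-E'_{g_0}h$ is $O(\e)$, and its tangential components are $O(x_0\e)$. The form $\xi=(S_1-\frac12(\tr S_1)g_0)(\nabla x,\cdot)$ satisfies $\partial_x\xi=\beta_{g_0}S_1+O(\e)$, and so $\xi=O(x_0\e)+\cO(\e')$. Now $\xi$ and the tangential components determine $S_1$ algebraically, so that $S_1=O(x_0\e)+\cO(\e')$. Since $x_0\leq4\mu^{-1/K}$, repeating this $10NK$ times gives \eqref{e4.4}.
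\end{proof}

We next fill the layer with the first two waves of each triple. These will not depend on the error to be cancelled. Put
\begin{equation}\label{e4.5}
w=(1-\chi_1)\chi_3\sum_\nu\phi_\nu\,2\re(w_{\nu,1}+w_{\nu,2}),\qquad P_1=w-GE_1w,\qquad P_2=-\tfrac12GE_2(P_1,P_1).
\end{equation}
Then $P_1-w$ is minor, $E_1P_1=\cO(\tau^{10})$, and $P_1$ contains only the modes $\pm(1,0)$, $\pm(0,1)$. By the Bianchi identity, $\beta E_2(P_1,P_1)=\cO(\tau^{10})$.

\begin{lemma}\label{l4.3}
There is a profile $P=P(\mu,N)$ on $\{0\leq x\leq4\mu^{-1/K},\ |v|\leq1\}$, vanishing for $\mu x\leq1$, with the regular bounds
\begin{equation}\label{e4.6}
P=\rho^{-2}(\tau P_1+\tau^2P_2)+\cO(\tau^3),\qquad E(g_0+P)=\cO(\tau^8).
\end{equation}
In particular $\bar P=\cO(\tau^2)$. Let $P_+=P(\mu_+,N_+)$. Then there is a profile $\widetilde P$ on $\{\frac12\leq\mu x\leq4\}$ with
\begin{equation}\label{e4.7}
\widetilde P=\bar P_+\ \text{ for }\mu x\leq1,\qquad\widetilde P-P=\cO(\tau^8),\qquad E(g_0+\widetilde P)=\cO(\tau_+^8).
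\end{equation}
\end{lemma}

\begin{proof}
All bounds here are regular. Suppose $h=\cO(\tau)$ and $E(g_0+h)=S+E_*$, where $S=\cO(\e)$ vanishes for $\mu x\leq1$, $E_*=\cO(\e_*)$ and $\e\leq\tau$. The Bianchi identity gives $\beta S=\cO(\tau\e+\e_*)$. By Lemma \ref{l4.2}(b), $h-\rho^{-2}GS$ has the same properties as $h$, with the same $E_*$ and with $\e$ replaced by $\tau\e+\e_*$.

To obtain $P$, start from $h=\rho^{-2}(\tau P_1+\tau^2P_2)$, $E_*=E(g_0)$ and $\e=\tau^3$, and apply this five times.

The profile $P_+$ is defined for $\mu x\leq4$. For $\mu x\geq\frac12$ it equals $\bar P_+$, and is $\cO(\tau_+^2)$. To obtain $\widetilde P$, start from $h=P+\bar P_+$, $E_*=E(g_0+\bar P_+)$, $\e=\tau^8$ and $\e_*=\tau_+^8$, and apply the same step $16K$ times.
\end{proof}

The mean $\bar P$ is the gravitational field of the waves. It vanishes on the side of the layer facing $\Sigma$, and on the other side it reaches the preceding layer.

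From now on $|v|\leq\ell$, with $\ell$ as in Lemma \ref{l3.3}. In the presence of $P$, slow sources can be removed without increasing their support.

\begin{lemma}\label{l4.4}
Let $S=\cO(\e)$ be slow and supported in $\{2\leq\mu x\leq3\}$, with $\beta S=\cO(\tau\e)$. Then there is a profile $k=\cO(\tau^{-2}\e)$, supported in the same set, with
$$E'_{g_0+P}(k)=S+\cO(\tau\e).$$
\end{lemma}

\begin{proof}
After multiplying $\e$ by some $\mu^\kappa$, we may assume that $S=O(\e)$ in the basis $dU,dv,dX^i$. Let $h,m_\nu,\zeta_\nu$ be given by Lemma \ref{l3.3}. They are supported in $\{2\leq\mu x\leq3\}$, where the cutoff in \eqref{e4.5} equals $1$. By \eqref{e3.14}, the terms with $\sigma>\mu^2$ make a negligible contribution to $\hat TS$. Define
$$\hat k_0=\sum_\nu\frac{\phi_\nu}{\overline{\phi_\nu^3}}\,2\re(\zeta_\nu w_{\nu,3}),\qquad
\hat k_1=-\hat GR_2(w,\hat k_0)+\sum_{\nu\in\mathcal N_0}\frac{\phi_\nu}{\overline{\phi_\nu^2}}\,2\re(m_\nu w_{\nu,1}).$$
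Here $\hat G$ is applied as in \eqref{e3.7}, that is, on $|v|\leq1$ and with the phases $\pm\Phi_{\nu,l}\pm\Phi_{\nu,3}$.

We regard these as profiles by writing $\Phi_{\nu,3}=-\theta_1-\theta_2-\sigma z$. By \eqref{e3.14}, $\zeta_\nu e^{-\ii\sigma z}=O(\mu^\kappa\e)$. So $\hat k_0$ and $\hat k_1$ are $O(\mu^\kappa\e)$, with $\kappa$ independent of $K_1$ and $K_2$. The profile $\hat k_0$ contains only the modes $\pm(1,1)$, and hence its products with $P_1$ contain only non-zero modes. Put
$$k_0=\hat k_0-GE_1\hat k_0,\qquad k_1=\hat k_1-G\big(E_1\hat k_1+E_2(P_1,k_0)\big).$$
By \eqref{e3.2}, \eqref{e4.3}, Lemma \ref{l4.2}(a) and the Bianchi identities for $\hat g$ and $g_0$, both corrections are minor, and
$$E_1k_0=\cO(\tau^{10}\e),\qquad E_1k_1+E_2(P_1,k_0)=\cO(\tau^{10}\e).$$
Expanding by means of \eqref{e4.6} therefore gives
$$\rho^{-2}E'_{g_0+P}(\tau^{-2}k_0+\tau^{-1}k_1+h)=T+\cO(\tau\e),$$
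where
$$T=E_1h+E_2(P_1,k_1)+E_2(P_2,k_0)+\tfrac12E_3(P_1,P_1,k_0).$$
Since $E(g_0+P)=\cO(\tau^8)$, the Bianchi identity at $g_0+P$ implies $\beta T=\cO(\tau\e)$. The same bound then holds for $\beta\bar T$. Hence
$$k(S)=\rho^{-2}\big(\tau^{-2}k_0+\tau^{-1}k_1+h-G(T-\bar T)\big)$$
satisfies $E'_{g_0+P}(k(S))=\bar T+\cO(\tau\e)$.

Only the modes $\pm(1,1)$ of $P_2$ contribute to $\bar T$. Up to minor terms, these are $-\phi_\nu^2\hat GR_2(w_{\nu,1},w_{\nu,2})$ and its conjugate. Comparing with \eqref{e3.7}, we find $\bar T=\hat TS+\text{minor}$. So by \eqref{e3.13},
$$S-\bar T=\hat H_0\beta(S-\bar T)+\text{minor}=O(\mu^{-1}\e)+\cO(\tau\e).$$
Moreover $S-\bar T$ is slow, is supported in $\{2\leq\mu x\leq3\}$, and has $\beta(S-\bar T)=\cO(\tau\e)$. Repeat the construction $N$ times, each time with the remainder in place of $S$, and add the results. The $j^{\rm th}$ remainder is $O(\mu^{-j}\e)+\cO(\tau\e)$. The exponent in the second term does not grow with $j$, since every remainder is $O(\e)$. This proves the lemma.
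\end{proof}

We can now formulate the inductive step. Let $B$ be the box of Theorem \ref{t4.1}, with $d$ small and $\mu^{-1/K}\leq d$. A smooth symmetric tensor $r$ on $B$ is \emph{$(\mu,N)$-admissible} if $r=0$ for $x\leq\mu^{-1/K}$, and
\begin{equation}\label{e4.8}
|\partial^Ir|\leq\mu^{|I|/2}\ \text{ for }|I|\leq20N,\qquad|E(g_0+r+\chi_0\bar P)|\leq\tau^7\ \text{ for }\mu x\geq4 .
\end{equation}

\begin{proposition}\label{p4.5}
There are $N_0=N_0(n)$ and thresholds $\mu_*(N)$, independent of $d$, with the following property. Let $N\geq N_0$ and $\mu\geq\mu_*(N)$, and let $r$ be $(\mu,N)$-admissible with $\|r\|_{C^4}\leq d^5$. Then there is a $(\mu_+,N_+)$-admissible $r_+$ with
\begin{equation}\label{e4.9}
\|r_+-r\|_{C^k}\leq\mu^{-N/2}\quad\text{for }k\leq N/2K .
\end{equation}
For $\mu x\leq4$, $r_+$ is given by a profile of the form $P+\cO(\tau^4)$.
\end{proposition}

\begin{proof}
Extend $r$ by zero across $x=0$, and by $\Ext$ across the other faces. Let $r'$ be its convolution at scale $\mu^{-1}$ with a compactly supported kernel of integral $1$, whose moments of orders $1,\dots,20N$ vanish. By \eqref{e4.8},
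$$\|r'-r\|_{C^k}\leq C\mu^k\tau^{10}\quad\text{for }k\leq N.$$
The extension has $C^4$ norm at most $Cd$. So $g=g_0+r'$ satisfies the hypotheses on the metric in Lemma \ref{l2.1}, with constants independent of $r$. We have $g=g_0$ for $\mu x\leq4$. For $\mu x\geq4$, the tensor $E(g+\chi_0\bar P)$ is $\cO(1)$ and has sup norm at most $C\tau^7$. By interpolation it is $\cO(\tau^6)$. In particular $E(g)=\cO(\tau)$ on $B$.

On $\{\mu x\geq\frac12\}$ consider the profile
$$\mathbf g=g+\chi_0P+\chi_3(\widetilde P-P).$$
By Lemma \ref{l4.3}, $E(\mathbf g)=\cO(\tau^6)$ everywhere, and $E(\mathbf g)=\cO(\tau_+^8)$ for $\mu x\leq3$. Let $E_*=\chi_2E(\mathbf g)=\cO(\tau_+^8)$, and keep it fixed.

Suppose inductively that $\mathbf g$ has been modified by $\cO(\tau^4)$, only in $\{\mu x\geq2\}$, so that
$$S=E(\mathbf g)-E_*=\cO(\e),\qquad\tau^{-1}\tau_+^8\leq\e\leq\tau^6 .$$
Then $S$ is supported in $\{\mu x\geq2\}$. Since $\mathbf g-g=\cO(\tau)$, the Bianchi identity gives $\beta_gS=\cO(\tau\e)$, and the same holds for $\bar S$ and $S-\bar S$. By Lemma \ref{l2.1} there is a slow $h=\cO(\e)$ with $E'_g(h)=\bar S+\cO(\tau\e)$. Cutting it off leaves the error
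$$\bar S-E'_g((1-\chi_2)h)=S'+\cO(\tau\e),\qquad S'=\chi_2\bar S+[E'_g,\chi_2]h .$$
Here $S'=\cO(\e)$ is supported in $\{2\leq\mu x\leq3\}$, and the first equality shows that $\beta S'=\cO(\tau\e)$. Let $k$ be given by Lemma \ref{l4.4} for $S'$, and put
$$\dot{\mathbf g}=\rho^{-2}G(S-\bar S)+(1-\chi_2)h+k=\cO(\tau^{-2}\e).$$
This is supported in $\{\mu x\geq2\}$. On the support of $k$ we have $\mathbf g=g_0+P+\cO(\tau^4)$, and so $E'_{\mathbf g}(\dot{\mathbf g})=S+\cO(\tau\e)$. The quadratic remainder is $\cO(\tau^{-4}\e^2)=\cO(\tau^2\e)$. Thus $\mathbf g-\dot{\mathbf g}$ satisfies the inductive bound with $\tau\e$ in place of $\e$.

After at most $16K$ steps, a number independent of $N$, we reach $E(\mathbf g)=\cO(\tau^{-1}\tau_+^8)$. For $N\geq N_0$ and $\mu$ large, this implies $|E(\mathbf g)|\leq\tau_+^7$.

Now make the substitution \eqref{e4.2}, and set $r_+=\mathbf g-g_0-\chi_1\bar P_+$. By \eqref{e4.7} this vanishes for $\frac12\le\mu x\leq1$, and we extend it by zero to $B$. Note that $\mu^{-1}=\mu_+^{-1/K}$, and that $\chi_1$ is the function $\chi_0$ of the next step. The second condition in \eqref{e4.8} for $r_+$ has just been proved for $\mu x\geq1$. For $\mu x\leq1$ it follows from \eqref{e4.6} applied to $P_+$.

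Each derivative of a substituted profile costs at most $C\rho^2=C\mu_+^{1/4}$, and $r_+-r'=\cO(\tau)$. This gives the first condition in \eqref{e4.8}, as well as \eqref{e4.9}. The last statement holds by construction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4.1}]
Take $N_1=N_0$, enlarged so that $N_1\geq8K$, and take $\mu_1\geq\mu_*(N_1)$ large. Put $d=\mu_1^{-1/K}$ and $\mu_{j+1}=\mu_j^K$. Let $N_{j+1}=N_j+1$ if $\mu_{j+1}\geq\mu_*(N_j+1)$, and $N_{j+1}=N_j$ otherwise. Then $N_j\to\infty$.

At the first step $\chi_0=1$ on $B$, and so $r_1=0$ is admissible by \eqref{e4.6}. Proposition \ref{p4.5} produces admissible tensors $r_j$, since the condition $\|r_j\|_{C^4}\leq d^5$ is preserved by \eqref{e4.9}. By \eqref{e4.9} again, $g_0+r_j$ converges in $C^\infty(B)$ to a Lorentz metric $g$. Each $r_j$ vanishes near $x=0$, so $g-g_0$ vanishes there to infinite order. The term $\chi_0\bar P$ in \eqref{e4.8} is supported in $\{x\leq2\mu_j^{-1/K}\}$, and hence $E(g)=0$. All choices have depended only on bounds for the derivatives of $g_0$.

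It remains to show that $g$ is not isometric to $g_0$. Consider the $j^{\rm th}$ layer, and drop the index $j$. On $\{\mu x\leq4\}$, Proposition \ref{p4.5} shows that $g-g_0$ differs from $\tau\rho^{-2}P_1$ by at most $\tau^{3/2}$ in $C^2$. Recall that $P_1(\partial_u,\cdot)=0$ and that $P_1-w$ is minor. So in the coordinates \eqref{e2.2},
\begin{equation}\label{e4.10}
\|g-g_0\|_{C^1(\{\mu x\leq4\})}\leq C\tau\rho^2 .
\end{equation}
Fix $\nu$, and consider the points with $\mu x=\frac52$ and $\phi_\nu(s)=1$. There, the components $R_{uiuj}$ of the curvatures of $g$ and $g_0$ differ by
\begin{equation}\label{e4.11}
-\tfrac12\partial_u^2(g-g_0)_{ij}+o(\tau\rho^4)=\tau\rho^4\big((\cos\theta_1+2\cos\theta_2)\,\tilde e_{ij}+o(1)\big),
\end{equation}
where $\tilde e_{ij}$ is the nowhere vanishing amplitude of $(w_{\nu,1})_{ij}$. These estimates are uniform in $j$ if the thresholds $\mu_*(N)$ are large enough. Every point of the face $\{x=0\}$ is a limit of such points with $\cos\theta_2=1$.

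Suppose that $g=F^*g_0$ locally, with $F$ fixing the face. Then $F$ maps the normal geodesics of $g$, with their parallel frames, to those of $g_0$. By \eqref{e4.10} and Gronwall's inequality, $F$ is within $C\tau\rho^2$ of the identity in $C^1$ on $\{\mu x\leq3\}$. Since the curvature of $g$ is the pull-back of that of $g_0$, the two differ there by at most $C\tau\rho^2$. This contradicts \eqref{e4.11}, and completes the proof of Theorems 4.1 and 1.1.
\end{proof}

\section{Embeddings, Pseudoconvexity and Isometry Extension.}

We begin with the constraint equations. Under the condition \eqref{e1.3}, they can be reduced to ordinary differential equations.

\begin{proof}[Proof of Corollary \ref{c1.2}]
Let $u$ be a local solution of the eikonal equation of $\gamma$ with $k=\nabla u\neq0$. Choose a null field $l$ with $\gamma(k,l)=1$, and write $\gamma=k\otimes l+l\otimes k+\gamma_\perp$. We seek $\pi=H\gamma-A$, which determines $A$, in the form
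$$\pi=a\,(k\otimes l+l\otimes k)+(2a-(n-1)b)\gamma_\perp+k\otimes Y+Y\otimes k+\psi\,k\otimes k ,$$
with $Y$ orthogonal to $k$ and $l$. Then $A(k,k)=0$. As an endomorphism $A$ is triangular, with the eigenvalue $a-(n-2)b$ twice and the eigenvalue $b$ with multiplicity $n-2$. So the scalar constraint reads
$$2a^2-(n-1)(n-2)b^2=R_\gamma-(n-1)\lambda .$$
For large $a$, this determines $b>0$ as a smooth function of $a$ and the point.

Since $\nabla^2u(k,\cdot)=0$, the equation $(\dv\pi)(k)=0$ is
$$k(a)=(a-(n-1)b)\,\Box_\gamma u .$$
Solve this along the integral curves of $k$, with large initial value. Next,
$$\dv(k\otimes Y+Y\otimes k+\psi\,k\otimes k)=\nabla_kY+\nabla_Yk+(\dv k)Y+\dv(Y+\psi k)\,k .$$
So the components of $\dv\pi=0$ orthogonal to $k$ and $l$ form a linear system of ordinary differential equations for $Y$. The remaining component is a linear ordinary differential equation for $\psi$. We obtain smooth null ruled data $(\gamma,A)$, and Theorem \ref{t1.1} applies.
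\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.3}]
Choose coordinates \eqref{e2.2} centered at $p$ with $\partial_v=k$ at $p$. The $v$-curves are geodesics, so that $\partial_vf=0$ and $\partial_v^2f>0$ at $p$. Hence the minimum $\tilde x$ of $f$ over small $v$ is a smooth function of $(u,x^i)$ near $p$. It satisfies $\tilde x\leq f$, and $d\tilde x=df$ at $p$. Thus $\Sigma=\{\tilde x=0\}$ is timelike and null ruled near $p$.

Theorem \ref{t1.1} gives a solution $g$, not equivalent to $g_0$, with $g=g_0$ on $\{\tilde x\leq0\}\supset\{f\leq0\}$. Suppose an isometry from $g$ to $g_0$ is the identity on $\{f\leq0\}$. It restricts to a local isometry of $g_0$ on the connected side $\{\tilde x<0\}$, and so is the identity there. It therefore fixes $\Sigma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1.4}]
Let $p$ be the given point of the bifurcation sphere. Take Kruskal coordinates $(t,\xi)$, with $\mathcal D=\{\xi>|t|\}$, and coordinates $y$ on the sphere. Normalize them so that $p=0$ and $g_0=-dt^2+d\xi^2+|dy|^2$ at $p$. Let $u$ solve the eikonal equation, with $\nabla u=\partial_t+\partial_{y^1}$ at $p$. Define $x$ near $p$ to be constant along $\nabla u$, with
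$$x=-\xi-|y|^2\quad\text{on }\{t=0\}.$$
The level sets of $x$ are timelike and null ruled.

Near $p$, the integral curves of $\nabla u$ satisfy $|d\xi/dt|\leq\frac12$. So the curve through a point $(t,\xi,y)$ of $\overline{\mathcal D}$ meets $\{t=0\}$ at a point $(0,\xi_0,y_0)$ with $\xi_0\geq\xi-|t|/2$. It follows that
\begin{equation}\label{e5.1}
-x\geq\xi-\tfrac12|t|+|y_0|^2\geq\tfrac12\xi+|y_0|^2\quad\text{on }\overline{\mathcal D}\text{ near }p.
\end{equation}
Hence the sets $\mathcal C_\epsilon=\overline{\mathcal D}\cap\{x\geq-\epsilon\}$ are compact for small $\epsilon>0$, and shrink to $p$ as $\epsilon\to0$.

Apply Theorem \ref{t4.1} to the side $\{x\geq-\epsilon\}$ of the hypersurface $\{x=-\epsilon\}$. The normalized metrics for different small $\epsilon$ may be taken to be translates of each other, so the size of $B$ is independent of $\epsilon$. Extending by $g_0$, we obtain Einstein metrics $g$ on a fixed open neighborhood $\mathcal W'\subset\mathcal W$ of $p$, with $g=g_0$ for $x\leq-\epsilon$. Fix $\epsilon$ with $\mathcal C_\epsilon\subset\mathcal W'$, and set $g=g_0$ outside $\mathcal W'$. This metric is smooth and Einstein away from the closed set $\partial\mathcal W'\cap\{x\geq-\epsilon\}$, which does not meet $\overline{\mathcal D}$. This gives (i).

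Let $q=(0,\epsilon,0)\in\{x=-\epsilon\}$. By \eqref{e5.1}, the outgoing radial light rays $\xi=\epsilon+|t|$, $y=0$, lie for $t\neq0$ in the open set $\mathcal D\setminus\mathcal C_\epsilon$, where $g=g_0$. So they are light rays of $g$, and they reach infinity.

Suppose $g$ has a timelike Killing field near $q$. In harmonic coordinates adapted to it, \eqref{e1.1} is an analytic elliptic system, and so $g$ is analytic, cf.~\cite{Mu}. The metric $g_0$ is also analytic, and has the same infinite jet at $q$. Therefore $F=\exp_q^{g_0}\circ(\exp^g_q)^{-1}$ is an isometry near $q$. It is the identity on an open cone in $\{x<-\epsilon\}$, and hence on that whole side near $q$. This contradicts Theorem \ref{t4.1}, and proves (ii).

Finally, a Killing field of $(\mathcal D,g)$ which equals the static field near infinity must equal it along the two rays. It is then timelike at $q$, and so (iii) follows from (ii).
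\end{proof}

\begin{remark}
{\rm The construction in Theorem \ref{t1.4} is local near the bifurcation sphere. It applies in the same way to any bifurcate Killing horizon, for instance that of a subextremal Kerr metric, and shows that the horizon Killing field need not extend inwards from infinity. The perturbation emerges from the past horizon and falls through the future horizon. Thus there is no conflict with uniqueness theorems which assume the entire exterior to be stationary.}
\end{remark}

\begin{remark}
{\rm Two existence questions are left open here. The first is whether Theorem \ref{t1.1} holds, on a given side of $\Sigma$, under the sole assumption that some tangent null geodesic bends strictly towards that side. The second is the analogue of Theorem \ref{t1.1} for arbitrary smooth Fefferman--Graham data at a timelike conformal infinity.}
\end{remark}

\end{document}
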